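\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Solvability implies rectifiability only in codimension one]{Solvability of the $L^p$ Dirichlet problem implies rectifiability only in codimension one}
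\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an Ahlfors--David regular boundary of codimension one, $L^p$ solvability of the Dirichlet problem for the Laplace or the heat equation forces uniform rectifiability. We prove that this fails in higher codimension. For integers $1\le d\le n-2$ we construct a purely unrectifiable $d$-regular set in $\R^n$ on which the elliptic and parabolic Poisson kernels of the David--Feneuil--Mayboroda operators $L_\alpha$ obey the same two-sided bounds as on a $d$-plane. Hence the theorem of David--Mayboroda and Feneuil has no converse, for any $\alpha$. The same set works for every operator that depends on the boundary in an isotropic and H\"older stable way. For the Laplace and heat equations themselves we obtain fractal examples of every dimension $d\in(n-2,n-1)$. Finally, we show that a flat boundary of codimension two may move along an arbitrary Lip$(1/2)$ path, with no condition on the half-order time derivative.
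\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

Consider an open set with interior corkscrews whose boundary is Ahlfors--David regular (ADR) of codimension one. If the Dirichlet problem is solvable with data in $L^p$ for some $p<\infty$, then the boundary is uniformly rectifiable. For the Laplace equation this was proved in \cite{HLMN,MT}. For the heat equation, with time-symmetric ADR boundary, it is the recent theorem of Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN2}. We ask whether this implication is a general law of potential theory or a special feature of codimension one, and we show that it is the latter.

Let $\Gamma\subset\R^n$ be $d$-ADR with $d<n-1$. Put $\sigma=\cH^d|_\Gamma$, $\Omega=\R^n\setminus\Gamma$ and $\delta=\dist(\cdot,\Gamma)$. If $d\le n-2$, then $\Gamma$ is polar, and the accepted substitutes for the Laplacian are the operators of David, Feneuil and Mayboroda \cite{DFM1,DFM2},
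\begin{equation}\label{Lalpha}
L_\alpha=-\dv\big(D_\alpha^{d+1-n}\nabla\big),\qquad D_\alpha(X)=\Big(\int_\Gamma|X-y|^{-d-\alpha}\,d\sigma(y)\Big)^{-1/\alpha},\qquad\alpha>0 .
\end{equation}
Here $D_\alpha\approx\delta$. These operators are examples of \emph{isotropic families} (Definition \ref{iso}). Such a family assigns to each ADR boundary an operator $L=-\dv(\delta^{d+1-n}A\nabla)$, in a way that commutes with isometries and is H\"older continuous with respect to the boundary. The choice $A=I$ is another example.

Let $\omega^X$ be the elliptic measure of $L$ in $\Omega$. Let $\omega^{X,t}$ be the parabolic measure of $b\,\partial_t+L$ in $\Omega\times\R$, where $b=b(X)$ is any function comparable to the weight of $L$. We are interested in the estimates
\begin{align}
\frac{d\omega^X}{d\sigma}(y)&\approx\frac{\delta(X)^\kappa}{|X-y|^{d+\kappa}},\label{ellker}\\
\frac{d\omega^{X,t}}{d\sigma\,ds}(y,s)&\asymp\frac{\delta(X)^\kappa}{(t-s)^{(d+2+\kappa)/2}}\exp\Big(-c\,\frac{|X-y|^2}{t-s}\Big)\mathbf 1_{\{s<t\}},\label{parker}
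\end{align}
where $\asymp$ allows different values of $c$ in the upper and lower bounds. With $\kappa=1$ these are the estimates that hold when $\Gamma$ is a $d$-plane. They imply $L^p$ solvability for every $p\in(1,\infty)$, and \eqref{ellker} implies that $\omega^X$ is $A_\infty$ with respect to $\sigma$. Our main result is the following.

\begin{theorem}\label{main}
Let $d,n$ be integers with $1\le d\le n-2$. There is a $d$-ADR, purely $d$-unrectifiable set $\Gamma\subset\R^n$ with the following property. Let $L$ be the operator assigned to $\Gamma$ by any isotropic family, for instance $L=L_\alpha$ with any $\alpha>0$. Then:
\begin{enumerate}
\item[(i)] the elliptic measure with pole at infinity equals $k\,d\sigma$, where $\log k$ is bounded and uniformly continuous;
\item[(ii)] \eqref{ellker} and \eqref{parker} hold with $\kappa=1$.
\end{enumerate}
In particular, the $L^p$ Dirichlet problem is solvable for all $p\in(1,\infty)$, both for $L$ in $\Omega$ and for $b\,\partial_t+L$ in $\Omega\times\R$, although $\Gamma$ is not uniformly rectifiable and $\Gamma\times\R$ is not parabolic uniformly rectifiable. Given the family and $\eps>0$, one can also arrange that $|\log k|\le\eps$, with an ADR constant depending only on $n$.
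\end{theorem}

The Laplace and heat equations do see boundaries of dimension $d\in(n-2,n-1)$. The same phenomenon occurs for them throughout this range.

\begin{theorem}\label{heat}
Let $n\ge2$ and $n-2<d<n-1$. There is a $d$-ADR set $\Gamma\subset\R^n$ such that harmonic measure in $\Omega$ satisfies \eqref{ellker}, and caloric measure in $\Omega\times\R$ satisfies \eqref{parker}, with $\kappa=d+2-n$. Thus the $L^p$ Dirichlet problem for the heat equation is solvable, for all $p\in(1,\infty)$, on time-symmetric ADR boundaries of every parabolic dimension in $(n,n+1)$.
\end{theorem}

In these two theorems the boundary is rough in space and does not move. In the third it is flat in space and rough in time. Write $X=(x,y)\in\R^{n-2}\times\R^2$. Given $\psi:\R\to\R^2$, set
\begin{equation}\label{Hpsi}
\Sigma_\psi=\{(x,\psi(t),t)\},\qquad\delta(X,t)=|y-\psi(t)|,\qquad H_\psi=\delta^{-1}\partial_t-\dv(\delta^{-1}\nabla).
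\end{equation}
For $n\ge3$ the spatial part of $H_\psi$ is a constant multiple of the operator $L_\alpha$ of the time slice, for every $\alpha$. The same recipe in codimension one gives the heat operator.

\begin{theorem}\label{graph}
Let $n\ge2$ and suppose that $|\psi(t)-\psi(s)|\le b_1|t-s|^{1/2}$ for all $s,t$. Then the parabolic measure of $H_\psi$ is absolutely continuous with respect to $dx\,dt$ on $\Sigma_\psi$, and the $L^p$ Dirichlet problem for $H_\psi$ in $\R^{n+1}\setminus\Sigma_\psi$ is solvable for all $p\in(1,\infty)$. In particular, $D_t^{1/2}\psi$ need not belong to $\mathrm{BMO}$.
\end{theorem}

Let us place these results in context. In codimension one, the elliptic theory culminated in the geometric characterization of $L^p$ solvability in \cite{AHMMT}; see \cite{HMMTZ} for variable coefficients. For the heat equation, Kaufman and Wu \cite{KW} found Lip$(1,1/2)$ graphs on which caloric measure is singular. Lewis and Murray \cite{LM} proved solvability when $D_t^{1/2}\psi\in\mathrm{BMO}$. That condition was shown to be necessary in \cite{BHMN1}, and \cite{BHMN2} removed the assumption that the boundary is a graph. Further work treats variable coefficients \cite{BFHH}, Carleson measure estimates \cite{BHHW}, and boundary measures that are not ADR \cite{MMP}. Theorems \ref{main} and \ref{heat} show that \cite{BHMN2} has no counterpart in higher codimension, and Theorem \ref{graph} does the same for \cite{BHMN1} in codimension two.

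For $d\le n-2$, the elliptic measure of $L_\alpha$ is $A_\infty$ on Lipschitz graphs with small constant \cite{DFM2}, and on all uniformly rectifiable sets, by David and Mayboroda \cite{DM3} and Feneuil \cite{F}. The converse is the free boundary problem of this theory. David, Engelstein and Mayboroda \cite{DEM} discovered that it fails for the single value $\alpha=n-d-2$, which requires $n-d>2$. In that case $D_\alpha$ is itself a solution, whatever $\Gamma$ is. Their work raised the question whether the converse holds for the other values of $\alpha$; see also \cite{DM3}. To our knowledge this has remained open for every other $\alpha$, and for all $\alpha$ when $n-d=2$. The known characterizations of uniform rectifiability in higher codimension \cite{DM2,FL} use finer information on the Green function. Theorem \ref{main} answers the question in the negative. It also shows that the converse cannot be recovered by passing to a different isotropic operator. This distinguishes it from examples such as \cite{DM1}, where the coefficients are designed for a given Cantor set.

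For the Laplacian, Azzam \cite{Az} proved that harmonic measure on a $d$-ADR boundary has dimension less than $d$ if $d>n-1$. Tolsa \cite{T2} proved the same for subsets of a hyperplane when $n-\frac32\le d<n-1$. In the other direction, David, Jeznach and Julia \cite{DJJ} constructed planar Cantor sets of dimension below $0.249$ on which harmonic measure is comparable to Hausdorff measure. They left open how large the dimension can be. By Theorem \ref{heat} it can be any number less than $1$.

\begin{remark}
We do not treat $L_\alpha$ for non-integer $d$, nor moving graphs of codimension greater than two. Isotropy is essential in Theorem \ref{main}. We do not know whether solvability for all the operators $-\dv(D_\alpha^{d+1-n}A\nabla)$ at once, with $A$ an arbitrary constant elliptic matrix, implies rectifiability.
\end{remark}

\subsection{Outline of the proof}
The proof of Theorem \ref{main} has three steps.

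\smallskip
\noindent{\bf Step 1 -- Homogeneous boundaries.} If the isometries preserving a boundary act transitively on it, then its elliptic measure with pole at infinity is a multiple of surface measure. A plane is one such boundary. In $\R^3$ there is another, the \emph{straight chain}, which consists of equal circles threaded at equal distances on a line. If the length of each circle equals the spacing, the chain has the same mass per unit length as the line.

\smallskip
\noindent{\bf Step 2 -- Stability.} Elliptic measure depends H\"older continuously on the boundary. Hence, if a boundary is close to a homogeneous one at every scale, with summable errors, then its Poisson kernel is bounded above and below. We measure closeness as in Tolsa's $\alpha$-numbers \cite{T1}, with planes replaced by homogeneous measures.

\smallskip
\noindent{\bf Step 3 -- The construction.} We replace each circle of a chain by a closed chain of much smaller circles of the same total length, and repeat. The limit resembles Antoine's necklace, but the circles are not linked. It is ADR and nowhere flat, and Step 2 applies to it.

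\smallskip
For Theorem \ref{heat} no homogeneous model is available. There we borrow from \cite{DJJ} the idea of correcting, at each generation, the error left by the previous one, and we implement it with polynomials of large degree. Theorem \ref{graph} rests on the fact that the drift in $H_\psi$ is divergence free off $\Sigma_\psi$, a cancellation in the spirit of \cite{DEM}.

\subsection{Organization of the paper}
Section \ref{s2} contains the definitions. In Section \ref{s3} we recall the boundary estimates that we use, and reduce \eqref{ellker} and \eqref{parker} to a bound for the measure with pole at infinity. Steps 1 and 2 occupy Section \ref{s4}, and Step 3 occupies Section \ref{s5}. Theorems \ref{heat} and \ref{graph} are proved in Sections \ref{s6} and \ref{s7}.

\section{Notation and definitions}\label{s2}

We write $B(x,r)$ for an open Euclidean ball, and $B_r=B(0,r)$. In space-time, distances are measured with $\|(X,t)\|=|X|+|t|^{1/2}$.

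\begin{definition}[ADR]
We let $\cM_d(M)$ be the class of nonzero Radon measures $\mu$ on $\R^n$ such that $M^{-1}r^d\le\mu(B(x,r))\le Mr^d$ for all $r>0$ and all $x$ in the support $\Gamma_\mu$ of $\mu$. Such measures are called $d$-ADR. We put $\Omega_\mu=\R^n\setminus\Gamma_\mu$ and $\delta_\mu=\dist(\cdot,\Gamma_\mu)$. A closed set $\Gamma$ is $d$-ADR if $\cH^d|_\Gamma$ is a $d$-ADR measure with support $\Gamma$.
\end{definition}

Every $d$-ADR measure is comparable to $\cH^d$ on its support. If $\Gamma$ is $d$-ADR, then $\Gamma\times\R$ is time-symmetric ADR of parabolic dimension $d+2$, with measure $d\sigma\,dt$. For a ball $B$ we define
\[
\dist_B(\mu,\nu)=\sup\Big\{\Big|\int\phi\,d\mu-\int\phi\,d\nu\Big|:\ \phi\text{ is $1$-Lipschitz and vanishes outside }B\Big\}.
\]
Let $\mu,\nu\in\cM_d(M)$, $y\in\Gamma_\mu$ and $B(y,1)\subset B$. Testing with $(t-|\cdot-y|)_+$, where $t=\min(1,\delta_\nu(y))$, gives
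\begin{equation}\label{haus}
\min(1,\delta_\nu(y))\le C\dist_B(\mu,\nu)^{1/(d+1)}.
\end{equation}

\begin{definition}[Isotropic family]\label{iso}
Fix $d<n-1$. An isotropic family assigns to every $d$-ADR measure $\mu$ a Borel field $A_\mu$ of real symmetric matrices on $\Omega_\mu$. We require that for each $M$ there be $\Lambda,\gamma>0$ such that, for $\mu,\nu\in\cM_d(M)$:
\begin{enumerate}
\item[(i)] $\Lambda^{-1}I\le A_\mu\le\Lambda I$;
\item[(ii)] $A_{g_\#\mu}(gX)=O A_\mu(X)O^T$ for every isometry $g$ of $\R^n$ with linear part $O$;
\item[(iii)] for $X\in\Omega_\mu\cap\Omega_\nu$ and $T\ge4$,
\[
|A_\mu(X)-A_\nu(X)|\le\Lambda\Big(T^{-1}+\delta_\mu(X)^{-d-1}\dist_{B(X,T\delta_\mu(X))}(\mu,\nu)\Big)^\gamma .
\]
\end{enumerate}
We set $L_\mu=-\dv(\delta_\mu^{d+1-n}A_\mu\nabla)$. The operator assigned to a set $\Gamma$ is $L_\sigma$, where $\sigma=\cH^d|_\Gamma$.
\end{definition}

Conjugating an isotropic family by a dilation gives an isotropic family with the same constants. We may therefore rescale freely.

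\begin{lemma}
For each $\alpha>0$ the operators \eqref{Lalpha} form an isotropic family.
\end{lemma}

\begin{proof}
Define $D_\mu$ by \eqref{Lalpha} with $\mu$ in place of $\sigma$, and let $A_\mu=(D_\mu/\delta_\mu)^{d+1-n}I$. Property (i) follows by summing over dyadic annuli, and (ii) is clear. For (iii), rescale so that $\delta_\mu(X)=1$, and put $e=\dist_{B(X,T)}(\mu,\nu)$. By (i) we may assume that $e$ is small. Apply \eqref{haus} at the point of $\Gamma_\mu$ nearest to $X$, and then at the point of $\Gamma_\nu$ nearest to $X$. This gives $|\delta_\nu(X)-1|\le Ce^{1/(d+1)}$. The function
\[
\phi(y)=\big(\max(|X-y|,\tfrac12)^{-d-\alpha}-T^{-d-\alpha}\big)_+
\]
is $C$-Lipschitz and vanishes outside $B(X,T)$. Also $|D_\mu(X)^{-\alpha}-\int\phi\,d\mu|\le CT^{-\alpha}$, and the same holds for $\nu$. Hence $|D_\mu(X)^{-\alpha}-D_\nu(X)^{-\alpha}|\le C(T^{-\alpha}+e)$, and (iii) follows.
\end{proof}

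The \emph{$L^p$ Dirichlet problem is solvable} if the solution with continuous, compactly supported data $f$ has non-tangential maximal function bounded in $L^p$ by $C\|f\|_p$. Suppose that the boundary is ADR of dimension $m$, in the Euclidean or the parabolic metric. Suppose also that for some $\kappa>0$ the Poisson kernel with pole $\mathbf X$ satisfies
\begin{equation}\label{major}
k^{\mathbf X}(\mathbf y)\le C\,\delta(\mathbf X)^\kappa\,\|\mathbf X-\mathbf y\|^{-m-\kappa}.
\end{equation}
Summing over dyadic annuli, we see that the non-tangential maximal function is dominated by the Hardy--Littlewood maximal function of $f$. So \eqref{major} implies solvability for all $p\in(1,\infty)$. Each of \eqref{ellker} and \eqref{parker} implies \eqref{major}.

\subsection{Conventions about constants}
The letters $C$ and $c$ denote large and small positive constants, which may change from line to line. In Sections \ref{s3} and \ref{s4} they depend only on $n$, $d$, $M$ and the constants of the operator. We write $a\approx a'$ for $ca\le a'\le Ca$.

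\section{Estimates for the Green function and the Poisson kernel}\label{s3}

In this section $\Gamma$ is $d$-ADR with $0<d<n-1$, and $L=-\dv(wA\nabla)$, with $A$ symmetric and uniformly elliptic and $w=\delta^{-\beta}$. We assume that either $\beta=n-d-1$, or $\beta=0$ and $d>n-2$. We put
\[
\kappa=d+2-n+\beta\in(0,1].
\]
For $x\in\Gamma$, the corkscrew point $X_{x,r}$ is a point of $B(x,r)$ with $\delta(X_{x,r})\ge cr$. A solution \emph{vanishes on $\Gamma$} if it has zero trace there.

The following facts are known. For $\beta=n-d-1$ see \cite[Chapters 2, 4, 8 and 11]{DFM1}, and \cite[Section 6]{DEM} for (d) and (e). Both cases are covered by the general theory in \cite{DFM3}. For the Laplacian see also \cite{Ai}.

\begin{lemma}\label{known}
There is $\gamma>0$ such that the following hold, for $x\in\Gamma$.
\begin{enumerate}
\item[(a)] $\Omega$ is a uniform domain, $w$ is an $A_2$ weight, and $\int_{B(x,r)}w\approx r^{n-\beta}$. Positive solutions satisfy Harnack's inequality in $\Omega$.
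\item[(b)] If $U$ is a ball and $z\in H^1_0(U\setminus\Gamma,w)$, then $\int_{\{\delta<t\}}wz^2\le Ct^2\int w|\nabla z|^2$ for all $t>0$.
\item[(c)] If $u\ge0$ is a solution in $B(x,Cr)\setminus\Gamma$ that vanishes on $\Gamma$, then $u\le C(\delta/r)^\gamma u(X_{x,r})$ in $B(x,r)$, and $\int_{B(x,r)}w|\nabla u|^2\le Cr^{-2}\int_{B(x,2r)}wu^2$.
\item[(d)] If $u,v$ are positive solutions in $B(x,R)\setminus\Gamma$ that vanish on $\Gamma$, and $r\le cR$, then
\[
\sup_{B(x,r)\setminus\Gamma}\frac uv\le\big(1+C(r/R)^\gamma\big)\inf_{B(x,r)\setminus\Gamma}\frac uv .
\]
\item[(e)] Up to a constant factor there is a unique positive solution $G$ in $\Omega$ that vanishes on $\Gamma$. Its Riesz measure $\omega^\infty$, the elliptic measure with pole at infinity, is doubling on $\Gamma$, and $\omega^\infty(B(x,r))\approx r^{d-\kappa}G(X_{x,r})$.
\end{enumerate}
\end{lemma}

The Riesz measure $\omega_u$ of a solution $u\ge0$ vanishing on $\Gamma$ is defined by
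\[
\int\phi\,d\omega_u=-\int wA\nabla u\cdot\nabla\phi
\]
for compactly supported Lipschitz $\phi$. It is non-negative, because $u$ is the limit of the subsolutions $(u-\eps)_+$. Applying this to differences, we obtain:
\begin{equation}\label{order}
\text{if $u\le v$ in an open set, then $\omega_u\le\omega_v$ in that set.}
\end{equation}
The same argument applies to solutions of the adjoint parabolic equation.

\begin{proposition}\label{kernel}
If $\omega^\infty\approx\sigma$, then \eqref{ellker} and \eqref{parker} hold, for every $b\approx w$.
\end{proposition}

\begin{proof}
By Lemma \ref{known}(e) and Harnack's inequality, $G\approx\delta^\kappa$. Consider the Dirichlet form $\int wA\nabla u\cdot\nabla v$ on $L^2(\R^n,b\,dX)$. Its intrinsic metric is comparable to the Euclidean one. It satisfies volume doubling and the Poincar\'e inequality, because $w\in A_2$ \cite{FKS}. For an unbounded inner uniform domain in such a space, Gyrya and Saloff-Coste \cite[Chapter 5]{GSC} proved that the Dirichlet heat kernel satisfies
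\[
p_t(X,Y)\asymp\frac{G(X)G(Y)}{\sqrt{V(X,\sqrt t)V(Y,\sqrt t)}}\,e^{-c|X-Y|^2/t},\qquad V(X,r)=\int_{B(X,r)}G^2b .
\]
Here we used that the inner distance of the uniform domain $\Omega$ is comparable to $|X-Y|$.

In our case $V(X,r)\approx r^n(r+\delta(X))^{2\kappa-\beta}$, and $n+2\kappa-\beta=d+2+\kappa$. Suppose that $\delta(Y)\le\sqrt t$. Then $\delta(X)\le\sqrt t+|X-Y|$, and powers of $1+|X-Y|/\sqrt t$ can be absorbed in the Gaussian. Hence
\begin{equation}\label{pt}
p_t(X,Y)\asymp G(Y)\,\delta(X)^\kappa\,t^{-(d+2+\kappa)/2}e^{-c|X-Y|^2/t}.
\end{equation}
The upper bound holds without the restriction on $\delta(Y)$ when $Y$ is near $\Gamma$ and $\delta(Y)\le|X-Y|$, by the same absorption.

Fix $(X,t)$. Let $g(Y,s)=p_{t-s}(X,Y)$ for $s<t$, and $g=0$ otherwise. Let $u$ be the solution of $(b\,\partial_t+L)u=0$ with boundary values $\varphi\in C_c^\infty(\R^{n+1})$. Duhamel's formula for $u-\varphi$ gives
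\[
\int\varphi\,d\omega^{X,t}=u(X,t)=\varphi(X,t)-\iint\big(wA\nabla g\cdot\nabla\varphi+b\,g\,\partial_s\varphi\big)\,dY\,ds .
\]
Thus, away from the pole, $\omega^{X,t}$ is the Riesz measure of the adjoint solution $g$. The function $G$ is also an adjoint solution, and its Riesz measure is $d\omega^\infty ds$. Now \eqref{parker} follows from \eqref{pt} and \eqref{order}, applied in small neighborhoods of boundary points. Integrating \eqref{parker} in $s$ gives \eqref{ellker}, since $\omega^X$ is the spatial marginal of $\omega^{X,t}$.
\end{proof}

\section{Proof of Theorem \ref{main}: approximation by homogeneous measures}\label{s4}

Fix an isotropic family and a constant $M$. For $\mu\in\cM_d(M)$, let $G_\mu$ and $\omega_\mu$ be the function and the measure given by Lemma \ref{known}(e) for $L_\mu$. Here $\beta=n-d-1$ and $\kappa=1$. We call $\nu$ \emph{homogeneous} if the isometries of $\R^n$ that preserve $\nu$ act transitively on $\Gamma_\nu$.

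\begin{lemma}\label{hom}
If $\nu\in\cM_d(M)$ is homogeneous, then $\omega_\nu$ is a constant multiple of $\nu$.
\end{lemma}

\begin{proof}
Let $g$ be an isometry that preserves $\nu$. By Definition \ref{iso}(ii) and uniqueness, $G_\nu\circ g=c_gG_\nu$ for some $c_g>0$. Hence $\omega_\nu(B(g^jx,1))=c_g^j\,\omega_\nu(B(x,1))$ for $x\in\Gamma_\nu$ and $j\in\Z$. Since $|g^jx-x|\le|j|\,|gx-x|$ and $\omega_\nu$ is doubling, the left side grows at most polynomially in $|j|$. So $c_g=1$. By transitivity, both $\omega_\nu(B(x,r))$ and $\nu(B(x,r))$ are independent of $x\in\Gamma_\nu$. Two such measures are proportional \cite[Theorem 3.4]{Ma}.
\end{proof}

\begin{lemma}[Stability]\label{stab}
There are $\eps_0,\gamma_0\in(0,1)$ with the following property. Let $\mu,\nu\in\cM_d(M)$, $x\in\Gamma_\mu$, $r>0$ and $0<\eps\le\eps_0$, and suppose that
\begin{equation}\label{close}
\dist_{B(x,r/\eps)}(\mu,\nu)\le\eps\,r^{d+1}.
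\end{equation}
Then there is $a\ge0$ such that
\[
\Big|\int\phi\,d\omega_\mu-a\int\phi\,d\omega_\nu\Big|\le C\eps^{\gamma_0}\,r\,\omega_\mu(B(x,r))
\]
for every $1$-Lipschitz $\phi\ge0$ that vanishes outside $B(x,4r)$.
\end{lemma}

\begin{proof}
We may assume that $x=0$, $r=1$ and $\omega_\mu(B_1)=1$. We write $G,\omega,\Gamma,\delta,w$ and $\cA=wA_\mu$ for the objects attached to $\mu$, and use primes for those attached to $\nu$. Let $\gamma\le1$ be at most the exponents in Definition \ref{iso} and Lemma \ref{known}. Put $\tau=\eps^{1/(4d+4)}$. The large number $R\le1/\tau$ will be chosen at the end.

\smallskip
\noindent\emph{Comparison of the coefficients.} By \eqref{haus}, $|\delta-\delta'|\le C\tau^4$ in $B_{4R}$. Let $X\in B_R$ with $\delta(X)\ge\tau$. Then $w'(X)/w(X)=1+O(\tau^3)$. With $T=1/\tau$, we have $B(X,T\delta(X))\subset B_{1/\eps}$ and $\delta(X)^{-d-1}\eps\le\tau$. So Definition \ref{iso}(iii) gives
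\begin{equation}\label{coef}
w'\approx w\quad\text{and}\quad|\cA-\cA'|\le C\tau^\gamma w\qquad\text{in }B_R\cap\{\delta\ge\tau\}.
\end{equation}

\noindent\emph{The energy near $\Gamma$ is small.} By Lemma \ref{known}(e), $G(X_{0,1})\approx1$. By Harnack's inequality and Lemma \ref{known}(c),
\[
\int_{B_{2R}}w|\nabla G|^2\le R^C,\qquad\lambda:=\sup\{G(X):X\in B_R,\ \delta(X)\le2\tau\}\le R^C\tau^\gamma .
\]
Let $\zeta$ be a $1$-Lipschitz cutoff, equal to $1$ on $B_R$ and to $0$ outside $B_{2R}$. Testing the equation for $G$ with $\zeta^2\min(G,\lambda)$ gives
\begin{equation}\label{low}
\int_{B_R\cap\{G\le\lambda\}}w|\nabla G|^2\le C\lambda\int_{B_{2R}}w|\nabla G|\le R^C\tau^\gamma .
\end{equation}

\noindent\emph{An $L_\nu$-solution close to $G$.} Put $v=(G-\lambda)_+$. In $B_R$ it vanishes on $\{\delta\le2\tau\}$, which is a neighborhood of $\Gamma'$. Let $h$ solve $L_\nu h=0$ in $B_R\setminus\Gamma'$, with
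\[
z:=h-v\in H_0^1(B_R\setminus\Gamma',w').
\]
Then $h\ge0$, and $h$ vanishes on $\Gamma'$. Extend $z$ by zero, and write $\|z\|^2=\int w'|\nabla z|^2$. Testing the equation for $h$ with $z$, we get
\begin{equation}\label{en}
c\|z\|^2\le-\int\cA'\nabla v\cdot\nabla z=\int(\cA-\cA')\nabla v\cdot\nabla z-\int\cA\nabla v\cdot\nabla z .
\end{equation}
By \eqref{coef}, the first integral on the right is at most $R^C\tau^\gamma\|z\|$.

For the second, let $\chi=\min(1,(\delta/\tau-1)_+)$. Then $\chi z$ has compact support in $\R^n\setminus\Gamma$, so it is a test function for $G$. Moreover $\chi=1$ on $B_R\cap\{G>\lambda\}$. Therefore
\[
\int\cA\nabla v\cdot\nabla z=\int_{\{G>\lambda\}}\cA\nabla G\cdot\nabla(\chi z)=-\int_{B_R\cap\{G\le\lambda\}}\cA\nabla G\cdot\nabla(\chi z).
\]
By \eqref{coef} and Lemma \ref{known}(b) for $\Gamma'$,
\[
\int w|\nabla(\chi z)|^2\le C\|z\|^2+C\tau^{-2}\int_{\{\delta'<3\tau\}}w'z^2\le C\|z\|^2 .
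\]
Together with \eqref{low} and \eqref{en}, this yields $\|z\|\le R^C\tau^{\gamma/2}$.

\smallskip
\noindent\emph{Comparison of the measures.} Let $\omega_h$ be the Riesz measure of $h$ for $L_\nu$, and let $\phi$ be as in the statement. Then
\[
\int\phi\,d\omega_h-\int\phi\,d\omega=\int\cA\nabla(G-v)\cdot\nabla\phi+\int(\cA-\cA')\nabla v\cdot\nabla\phi-\int\cA'\nabla z\cdot\nabla\phi .
\]
We have $\int_{B_4}(w+w')\le C$. We apply the Cauchy--Schwarz inequality to the three terms, and use \eqref{low}, \eqref{coef} and the bound for $\|z\|$ respectively. This gives a constant $C_1\ge1$ such that
\[
\Big|\int\phi\,d\omega_h-\int\phi\,d\omega\Big|\le R^{C_1}\tau^{\gamma/2}.
\]
Choose $R=\tau^{-\gamma/(4C_1)}$, so that the right side equals $\tau^{\gamma/4}$. In particular $\int\phi\,d\omega_h\le C$, because $\omega$ is doubling.

Finally we apply Lemma \ref{known}(d) to $h$ and $G'$, at a point of $\Gamma'$ within $C\tau^4$ of $0$. It gives $a\ge0$ with $aG'\le h\le(1+CR^{-\gamma})aG'$ in $B_4$; if $h$ is not positive, then it vanishes there and we take $a=0$. By \eqref{order},
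\[
0\le\int\phi\,d\omega_h-a\int\phi\,d\omega'\le CR^{-\gamma}\int\phi\,d\omega_h\le CR^{-\gamma}.
\]
Both $\tau^{\gamma/4}$ and $R^{-\gamma}$ are positive powers of $\eps$, so the lemma follows.
\end{proof}

\begin{proposition}\label{crit}
Let $\mu\in\cM_d(M)$, and let $\eps_i\in(0,1]$, $i\in\Z$, satisfy $S:=\sum_i\eps_i^{\gamma_0}<\infty$. Suppose that whenever $x\in\Gamma_\mu$ and $\eps_i<1$, there is a homogeneous $\nu\in\cM_d(M)$ for which \eqref{close} holds with $r=2^i$ and $\eps=\eps_i$. Then $\omega_\mu$ can be normalized so that $\omega_\mu=k\,\mu$, where $|\log k|\le CS$ and $\log k$ is uniformly continuous.
\end{proposition}

\begin{proof}
For $x\in\Gamma_\mu$ put $\phi_{x,r}=(r-|\cdot-x|)_+$ and
\[
\Theta(x,r)=\int\phi_{x,r}\,d\omega_\mu\Big/\int\phi_{x,r}\,d\mu .
\]
We claim that
\begin{equation}\label{theta}
\Big|\log\frac{\Theta(x',r')}{\Theta(x,2^i)}\Big|\le C\eps_i^{\gamma_0}\qquad\text{if }x'\in\Gamma_\mu,\quad|x'-x|\le2^i,\quad2^{i-1}\le r'\le2^{i+1}.
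\end{equation}
Normalize so that $i=0$ and $\omega_\mu(B(x,1))=1$. By doubling, the integrals of $\phi_{x',r'}$ against $\omega_\mu$ and $\mu$ are both comparable to $1$. This proves \eqref{theta} unless $\eps:=\eps_i$ is small. If it is small, Lemmas \ref{stab} and \ref{hom} give $a'\ge0$, independent of $(x',r')$, such that
\[
\int\phi_{x',r'}\,d\omega_\mu=a'\int\phi_{x',r'}\,d\nu+O(\eps^{\gamma_0})=a'\Big(\int\phi_{x',r'}\,d\mu+O(\eps)\Big)+O(\eps^{\gamma_0}).
\]
Hence $\Theta(x',r')=a'(1+O(\eps^{\gamma_0}))$, and \eqref{theta} follows.

By \eqref{theta}, $\Theta(x,2^i)$ has a positive finite limit as $i\to+\infty$, and this limit does not depend on $x$. Normalize $\omega_\mu$ so that the limit is $1$. Then $|\log\Theta(x,2^i)|\le CS$ for all $x$ and $i$. In particular $\omega_\mu\ll\mu$. Also by \eqref{theta}, the limit $k(x)=\lim_{i\to-\infty}\Theta(x,2^i)$ exists, and
\[
|\log k(x)-\log k(x')|\le C\sum_{l\le i}\eps_l^{\gamma_0}\qquad\text{when }|x-x'|\le2^i .
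\]
By the Lebesgue differentiation theorem, $k$ is the density of $\omega_\mu$.
\end{proof}

\section{Proof of Theorem \ref{main}: construction of the set}\label{s5}

In this section constants depend only on $n$, unless otherwise indicated.

\subsection{Chains and necklaces in $\R^3$}
A \emph{straight chain of period $\rho$} is a union of circles of length $\rho$. Their centers lie on a line, at consecutive distances $\rho$, and each circle lies in a plane normal to the line. Length measure on a straight chain is $1$-ADR with an absolute constant. It is homogeneous, because it is invariant under rotations about the line and under translation by $\rho$ along the line.

Given a circle $\mathcal C$ of length $\rho$, a \emph{necklace of $N$ beads over $\mathcal C$} consists of $N$ circles of length $\rho/N$. Their centers are equally spaced on $\mathcal C$, and each lies in the plane normal to $\mathcal C$ at its center.

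Fix an integer $N\ge100$, and put
\[
N_j=2^jN,\qquad\rho_1=1,\qquad\rho_{j+1}=\rho_j/N_j\quad(j\ge1),\qquad\rho_0=N_0=\infty .
\]
For each $j\ge1$ fix a circle $\mathcal C_j$ of length $\rho_j$. Fix also isometries $g_{j,l}$, $1\le l\le N_j$, that map $\mathcal C_{j+1}$ onto the beads of a necklace over $\mathcal C_j$. Let $g_{0,l}$, $l\in\Z$, be isometries that map $\mathcal C_1$ onto the circles of a straight chain of period $1$. The \emph{circles of generation $j$} are the sets
\[
g_{0,l_0}g_{1,l_1}\cdots g_{j-1,l_{j-1}}(\mathcal C_j).
\]
Let $E_j$ be their union, and let $m_j=\cH^1|_{E_j}$.

Distinct circles of generation $j$ are at distance at least $\rho_j/2$ from each other. This is clear for $j=1$. Beads of generation $j+1$ have radius less than $0.16\rho_{j+1}$. On a given necklace their centers are at least $0.99\rho_{j+1}$ apart. On different necklaces their centers are at least $\rho_j/2$ apart, by induction. The claim follows.

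Divide each circle of generation $j$ into arcs of length $\rho_{j+1}$, centered at the centers of its beads. Map each arc onto its bead, preserving length. This carries $m_j$ to $m_{j+1}$ and moves points by at most $\frac23\rho_{j+1}$. The compositions of these maps converge. Hence $m_j$ converges weakly to a measure $m$, and
\begin{equation}\label{transport}
\text{$m$ is the image of $m_j$ under a map that moves points by at most $\rho_{j+1}$.}
\end{equation}
Let $E$ be the support of $m$. For each $j$, $E$ is the disjoint union of compact \emph{pieces}, one within distance $\rho_{j+1}$ of each circle of generation $j$. Each piece has mass $\rho_j$. All pieces of generation $j$ are congruent, by construction.

By the separation of the circles, $m_j(B(y,r))\approx r$ for $y\in E_j$ and $r\le10\rho_j$. For $j=1$ this holds for all $r$. By \eqref{transport}, $m(B(x,r))\approx r$ for $x\in E$ and $4\rho_{j+1}\le r\le4\rho_j$. So $m$ is $1$-ADR with an absolute constant.

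\begin{lemma}\label{approx}
Let $x\in E$ and $j\ge1$. Let $\mathcal C$ be the circle of generation $j$ whose piece contains $x$, and let $\nu$ be length measure on the straight chain of period $\rho_j$ that contains $\mathcal C$. Then for all $R>0$,
\[
\dist_{B(x,R)}(m,\nu)\le C\Big(\frac{\rho_{j+1}}R+\frac R{\rho_{j-1}}\Big)R^2 .
\]
\end{lemma}

\begin{proof}
The left side is always at most $CR^2$, so we may assume that $\rho_{j+1}\le R\le\rho_{j-1}/100$. By \eqref{transport}, $\dist_{B(x,R)}(m,m_j)\le C\rho_{j+1}R$. It remains to compare $m_j$ with $\nu$. They are equal if $j=1$. They agree in $B(x,R)$ if $R\le\rho_j/4$, since that ball meets no circle of either family other than $\mathcal C$.

So let $j\ge2$ and $R>\rho_j/4$. The only circles of generation $j$ that meet $B(x,R)$ are beads of the necklace containing $\mathcal C$. Number these beads cyclically by integers $l$ with $|l|\le N_{j-1}/2$, giving $\mathcal C$ the number $0$. Number the circles of the straight chain in the same direction. In both families, only indices with $|l|\rho_j\le5R$ can meet $B(x,R)$, and such indices satisfy $|l|\le N_{j-1}/20$.

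The $l$-th bead is the image of $\mathcal C$ under the rotation by the angle $2\pi l\rho_j/\rho_{j-1}$ about the axis of the parent circle. The $l$-th circle of the chain is the translate of $\mathcal C$ by $l\rho_j$ along the tangent to the parent circle. On $\mathcal C$ these two motions differ by at most
\[
C\,(l^2+|l|)\,\rho_j^2/\rho_{j-1}\le CR^2/\rho_{j-1}.
\]
The circles involved have total length at most $CR$. Hence $\dist_{B(x,R)}(m_j,\nu)\le CR^3/\rho_{j-1}$.
\end{proof}

\subsection{Conclusion of the proof}
Since $n\ge d+2$, we may define
\[
\Gamma=E\times\R^{d-1}\times\{0\}\subset\R^3\times\R^{d-1}\times\R^{n-d-2}.
\]
The product measure $m\times\cH^{d-1}$ on $\Gamma$ is $d$-ADR, so it is comparable to $\sigma=\cH^d|_\Gamma$. Consider the products of a piece of generation $j$ with a half-open dyadic cube of $\R^{d-1}$ of a given size. These sets partition $\Gamma$ and are congruent to each other, so they have equal $\sigma$-measure. As the generation and the size vary, they generate the Borel sets. Hence $\sigma=c_0\,m\times\cH^{d-1}$ for a constant $c_0\approx1$.

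Let $x\in\Gamma$ and $j\ge1$. Let $\nu_{x,j}=c_0\,\nu\times\cH^{d-1}$, with $\nu$ given by Lemma \ref{approx} for the projection of $x$ to $E$. This measure is homogeneous. Both $\sigma$ and $\nu_{x,j}$ belong to $\cM_d(M)$, with $M=M(n)$. Lemma \ref{approx} and Fubini's theorem give
\begin{equation}\label{approxd}
\dist_{B(x,R)}(\sigma,\nu_{x,j})\le C_2\Big(\frac{\rho_{j+1}}R+\frac R{\rho_{j-1}}\Big)R^{d+1}\qquad(R>0).
\end{equation}

The intervals $J_j=[\sqrt{\rho_j\rho_{j+1}},\sqrt{\rho_{j-1}\rho_j})$, $j\ge1$, partition $(0,\infty)$. For $r\in J_j$ put
\[
e(r)=\frac{\rho_{j+1}}r+\frac r{\rho_{j-1}},\qquad\eps(r)=\min\big(1,(C_2e(r))^{1/(d+3)}\big).
\]
If $\eps=\eps(r)<1$, then \eqref{approxd} with $R=r/\eps$ gives
\[
\dist_{B(x,r/\eps)}(\sigma,\nu_{x,j})\le C_2e(r)\,\eps^{-d-2}r^{d+1}=\eps\,r^{d+1},
\]
which is \eqref{close}. On $J_j$ the two terms of $e(r)$ are at most $N_j^{-1/2}$ and $N_{j-1}^{-1/2}$. Each of them is geometric along dyadic values of $r$. So for every $\vartheta>0$,
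\[
\sum_{i\in\Z}e(2^i)^\vartheta\le C_\vartheta\sum_{j\ge1}N_j^{-\vartheta/2}\le C_\vartheta N^{-\vartheta/2}.
\]
Thus Proposition \ref{crit} applies to $\sigma$, with $\eps_i=\eps(2^i)$, for every isotropic family. This proves (i), and (ii) follows from Proposition \ref{kernel}. The constant $M$ does not depend on $N$. So for a given family, $S\to0$ as $N\to\infty$, and $|\log k|$ is as small as we like.

It remains to prove unrectifiability. By \eqref{approxd}, for each $T\ge1$ and uniformly in $x\in\Gamma$,
\[
\rho_j^{-d-1}\dist_{B(x,T\rho_j)}(\sigma,\nu_{x,j})\to0\qquad\text{as }j\to\infty .
\]
Hence at every point of $\Gamma$, $\sigma$ has a tangent measure supported on the product of a straight chain with $\R^{d-1}$. This set is not contained in a $d$-plane. If $\Gamma$ had a rectifiable subset of positive measure, all tangent measures of $\sigma$ would be flat at almost every point of that subset \cite[Chapters 14 and 16]{Ma}. So $\Gamma$ is purely unrectifiable.

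The same convergence shows that the $L^2$ $\beta$-numbers of $\Gamma$ are bounded below at all points and all scales in $[\rho_j,2\rho_j]$, for large $j$. The same is true of the parabolic $\beta$-numbers of $\Gamma\times\R$, taken with respect to time-independent planes. So the Carleson condition that defines uniform rectifiability fails for both sets. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{heat}}\label{s6}

Put $s=d+2-n\in(0,1)$, and identify $\R^2$ with $\mathbb C$. We shall construct an $s$-regular Cantor set whose natural measure is its equilibrium measure. Let $N$ be a large integer, and put
\[
\rho=N^{-1/s},\qquad\eta=N\rho=N^{1-1/s}.
\]
Note that $\eta\to0$ as $N\to\infty$. In the next lemma and its proof, $C$ is an absolute constant, and $o(1)$ denotes a quantity that tends to $0$ as $N\to\infty$, uniformly in the generation.

\begin{lemma}\label{poly}
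If $N$ is large enough, there are polynomials $F_k$, $k\ge0$, whose zeros are simple and form sets $Z_k$ with $N^k$ elements. Each $a\in Z_k$ has $N$ children in $Z_{k+1}$, and the following hold.
\begin{enumerate}
\item[(a)] If $a\in Z_k$ and $0<|z-a|\le\rho^k/(100\eta)$, then
\[
\Big|\log\frac{\rho^k|F_k(z)|}{|z-a|}\Big|\le\frac1{100}.
\]
\item[(b)] Each child $a'$ of $a\in Z_k$ satisfies $0.9\rho^k\le|a'-a|\le1.1\rho^k$. Distinct children of $a$ are at least $\rho^k/N$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $F_0(z)=z$, and suppose that $F_0,\dots,F_k$ have been constructed. By (b), the descendants of a point of $Z_j$ lie within $1.2\rho^j$ of it. Hence two points of $Z_k$ whose last common ancestor lies in $Z_{k-i}$ are at least $\rho^{k-i}/(2N)$ apart. For $a\in Z_k$ this gives
\begin{equation}\label{sep}
\min_{\tilde a\in Z_k\setminus\{a\}}|a-\tilde a|\ge\frac{\rho^k}{2\eta},\qquad\sum_{\tilde a\in Z_k\setminus\{a\}}\frac{\rho^k}{|a-\tilde a|}\le2N\sum_{i\ge1}(N\rho)^i\le N .
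\end{equation}

\noindent\emph{Choice of the children.} Fix $a\in Z_k$, and write $z=a+\rho^k\zeta$ and $f(\zeta)=F_k(z)$. By (a), $f=\zeta e^{H}$ on $|\zeta|\le1/(100\eta)$, where $H$ is holomorphic and $|\operatorname{Re}H|\le1/100$. Thus $|H'|\le C\eta$ on $|\zeta|\le10$. With $\lambda=f'(0)$, we have $\big|\log|\lambda|\big|\le1/100$ and
\begin{equation}\label{lin}
f(\zeta)-f(\tilde\zeta)=\lambda(\zeta-\tilde\zeta)(1+o(1))\qquad(|\zeta|,|\tilde\zeta|\le10).
\end{equation}
By \eqref{lin} and Rouch\'e's theorem, the equation
\[
f(\zeta)^N=\lambda^{-1}
\]
has exactly $N$ solutions $\zeta_1,\dots,\zeta_N$ in $|\zeta|\le10$, one for each $N$-th root of $\lambda^{-1}$. They are simple. They satisfy $0.98\le|\zeta_j|\le1.02$, and they are at least $1/N$ apart. We take $a_j=a+\rho^k\zeta_j$ as the children of $a$, so (b) holds. The right side $\lambda^{-1}$ is chosen to cancel the error inherited from generation $k$. Define
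\[
Q_a(z)=\prod_{j=1}^N\frac{z-a_j}{z-a},\qquad F_{k+1}=\eta^{-1}F_k^N\prod_{a\in Z_k}Q_a .
\]
This is a polynomial. Its zeros are the children of the points of $Z_k$, and they are simple.

\smallskip
\noindent\emph{The form of $F_{k+1}$ near $a$.} In the coordinate $\zeta$, the function $(1-\lambda^{-1}f^{-N})/Q_a$ is holomorphic and has no zeros in $|\zeta|\le10$. Write it as $e^\Phi$. After adjusting $\Phi$ by a multiple of $2\pi i$, we have
\[
\log(1-\lambda^{-1}f^{-N})=\Phi+\log Q_a\qquad(2\le|\zeta|\le10).
\]
Here the logarithm on the left is the principal one, and $\log Q_a=\sum_j\log(1-\zeta_j/\zeta)$ is holomorphic in $|\zeta|\ge2$ and vanishes at infinity. So this is the Laurent decomposition of the left side. On $|\zeta|=4$ the left side is at most $C3^{-N}$ in modulus. Cauchy's formula gives
\[
|\Phi|\le C3^{-N}\quad(|\zeta|\le2),\qquad|\log Q_a|\le C3^{-N}|\zeta|^{-1}\quad(|\zeta|\ge8).
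\]
Apply the second bound to all the other points $\tilde a\in Z_k$. By \eqref{sep}, $\sum_{\tilde a\ne a}|\log Q_{\tilde a}(z)|\le CN3^{-N}$ when $|z-a|\le2\rho^k$. Since $f^NQ_a=(f^N-\lambda^{-1})e^{-\Phi}$, we conclude that
\begin{equation}\label{form}
F_{k+1}(z)=\eta^{-1}\big(f(\zeta)^N-\lambda^{-1}\big)(1+o(1))\qquad(|\zeta|\le2).
\end{equation}

\noindent\emph{Verification of} (a). Let $0<|z-a_j|\le\rho^{k+1}/(100\eta)$, which means that $|\zeta-\zeta_j|\le1/(100N)$. Then $f(\zeta)^N=\lambda^{-1}e^\xi$ with $\xi=N\log(f(\zeta)/f(\zeta_j))$. We have $|f(\zeta_j)|=1+o(1)$. So by \eqref{lin},
\[
|\xi|=N|\lambda|\,|\zeta-\zeta_j|\,(1+o(1))\le0.011 .
\]
Insert this in \eqref{form}. The factor $|\lambda|$ cancels, and $N/\eta=1/\rho$. Therefore
\[
|F_{k+1}(z)|=\frac{|z-a_j|}{\rho^{k+1}}\,\Big|\frac{e^\xi-1}\xi\Big|\,(1+o(1)).
\]
For $|\xi|\le0.011$ we have $\big|\log|(e^\xi-1)/\xi|\big|\le0.006$. So (a) holds for $F_{k+1}$, provided $N$ exceeds a bound that depends only on $s$.
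\end{proof}

Fix such an $N$. From now on constants may depend on it. For $a\in Z_k$, let $K_a$ be the set of limits of chains of descendants of $a$, and let $K=K_0$ be the set corresponding to the root. Then $K_a$ lies within $1.2\rho^k$ of $a$. By \eqref{sep}, the sets $K_a$, $a\in Z_k$, are at mutual distance at least $\rho^k$. Let $m$ be the probability measure on $K$ with $m(K_a)=N^{-k}=\rho^{ks}$. Then $m(B(z,r))\approx r^s$ for $z\in K$ and $r\le1$.

Put $U(z)=\int\log|z-z'|\,dm(z')$. Since $m(B(z,r))\le Cr^s$ and $s<1$, the function $U$ is $s$-H\"older continuous on $\mathbb C$. We claim that $U$ is constant on $K$. Write
\[
N^{-k}\log|F_k|=U_k+c_k,\qquad U_k(z)=N^{-k}\sum_{a\in Z_k}\log|z-a|,
\]
where $c_k$ is a constant. Let $z\in K_a$ with $a\in Z_k$. By (b), $\rho^k/2\le|z-a|\le1.2\rho^k$. By (a), it follows that $|U_k(z)+c_k|\le CN^{-k}$. Moreover, by \eqref{sep} and the regularity of $m$,
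\[
|U(z)-U_k(z)|\le\int_{K_a}\Big|\log\frac{|z-z'|}{|z-a|}\Big|\,dm(z')+CN^{-k}\sum_{\tilde a\ne a}\frac{\rho^k}{|a-\tilde a|}\le CN^{-k}.
\]
Hence $U(z)=-\lim_kc_k$, which proves the claim.

Let $G_K=U-U|_K$. This function vanishes on $K$, is harmonic off $K$, and tends to $+\infty$ at infinity. So $G_K\ge0$, and $\Delta G_K=2\pi m$.

To obtain an unbounded set, fix $z_0\in K$ and consider the functions $\rho^{-js}G_K(z_0+\rho^jz)$. They vanish at $0$ and are uniformly $s$-H\"older continuous. Their Laplacians are uniformly $s$-regular for radii up to $\rho^{-j}$. Along a subsequence they converge locally uniformly to a function $G_\infty\ge0$, with $\Delta G_\infty=2\pi m_\infty$ for an $s$-ADR measure $m_\infty$. The function $G_\infty$ vanishes on the support $K_\infty$ of $m_\infty$. It is positive on the complement of $K_\infty$, which is connected by Lemma \ref{known}(a).

Finally let $\Gamma=K_\infty\times\R^{n-2}$, and regard $G_\infty$ as a function on $\R^n$ that depends only on the first two variables. It is the function of Lemma \ref{known}(e) for the Laplacian. Its Riesz measure $2\pi m_\infty\times\cH^{n-2}$ is $d$-ADR, and hence comparable to $\sigma$. Proposition \ref{kernel}, with $\beta=0$, $b=1$ and $\kappa=s$, completes the proof of Theorem \ref{heat}. \qed

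\section{Proof of Theorem \ref{graph}}\label{s7}

In this section constants depend only on $n$ and $b_1$, and we may assume that $b_1\ge1$. We have
\[
\delta H_\psi=\partial_t-\Delta+\frac{y-\psi(t)}{|y-\psi(t)|^2}\cdot\nabla_y .
\]
Fix a pole $(x_0,y_0,t_0)$. The parabolic measure is the exit distribution of the associated diffusion, run backward in time from the pole. To describe it, put
\[
\xi(s)=\psi(t_0-s),\qquad\varrho(s,y)=|y-\xi(s)|,\qquad\bb(s,y)=-\frac{y-\xi(s)}{\varrho(s,y)^2}.
\]
Let $Y$ solve $dY=\sqrt2\,dW+\bb(s,Y)\,ds$ in $\R^2$, up to the time $\tau$ at which $\varrho(s,Y_s)$ reaches $0$. Let $\PP_{s,y}$ be its law when started from $y$ at time $s$. The $x$-component of the diffusion is an independent Brownian motion. So the main task is to estimate the law of $\tau$.

We use two elementary facts. First, for any interval $I$, the function $\PP_{s,y}(\tau\in I)$ solves
\begin{equation}\label{back}
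\partial_su+\Delta u+\bb\cdot\nabla u=0\qquad\text{in }\{\varrho>0\}.
\end{equation}
Since $|\bb|=1/\varrho$, the interior Harnack and local boundedness estimates hold for \eqref{back}, uniformly on cylinders of size $c\varrho$. Second,
\begin{equation}\label{cross}
\PP\big(\varrho(s,Y_s)\text{ crosses }[R/2,R]\text{ during a given time interval of length }h\big)\le Ce^{-cR^2/h}.
\end{equation}
Indeed, during a crossing $|\bb|\le2/R$, and $\xi$ moves by at most $b_1\sqrt h$. So if $h\le cR^2$, then $W$ must oscillate by at least $cR$. In particular, $\PP_{s,y}(\tau\le s+h)\le Ce^{-c\varrho(s,y)^2/h}$.

\begin{lemma}\label{mass}
There is $\theta>0$ such that, for all $s$, $y$ and $h>0$,
\begin{gather}
\PP_{s,y}(\tau>s+h)\le C\big(\varrho(s,y)^2/h\big)^\theta,\label{surv}\\
\int_{\R^2}\PP_{s,y}(\tau\le s+h)\,dy=2\pi h .\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
For $\eps>0$, mollify $\xi$ to obtain $\xi_\eps$ with $|\xi-\xi_\eps|\le\eps/4$ and $|\xi_\eps'|\le C/\eps$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $B_{1/2}$ and $\chi=1$ outside $B_1$. Put
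\[
\chi_\eps(s,y)=\chi\Big(\frac{y-\xi_\eps(s)}\eps\Big),\qquad F_\eps=\partial_s\chi_\eps-\Delta\chi_\eps+\bb\cdot\nabla\chi_\eps .
\]
Then $|F_\eps|\le C\eps^{-2}$, and $F_\eps$ is supported in $\{\eps/4\le\varrho\le5\eps/4\}$. The first two terms of $F_\eps$ have integral zero in $y$. Computing the third in polar coordinates about $\xi(s)$, we get
\[
\int F_\eps(s,y)\,dy=-2\pi .
\]
Now $\dv\bb=0$ where $\varrho>0$. So every bounded solution $u$ of \eqref{back} with Gaussian decay in $y$ satisfies
\begin{equation}\label{bal}
\frac d{ds}\int u\chi_\eps\,dy=\int uF_\eps\,dy .
\end{equation}
For supersolutions, \eqref{bal} holds with $\le$, in the sense of distributions.

Fix $T$, and let $u(s,y)=\PP_{s,y}(\tau\le T)$. Let $u_\eps(s,y)$ be the probability that $Y$ enters the open tube $\{\varrho<2\eps\}$ before time $T$. As the hitting probability of an open set, $u_\eps$ is a supersolution for $s<T$. It equals $1$ on the support of $F_\eps$, and it has Gaussian decay by \eqref{cross}. By \eqref{bal}, $\int u_\eps(s,y)\,dy\ge2\pi(T-s)$ for almost every $s<T$. As $\eps\to0$, the functions $u_\eps$ decrease to a limit that is at most $u$. Since $u$ is continuous off the curve, we get
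\begin{equation}\label{lower}
\int u(s,y)\,dy\ge2\pi(T-s)\qquad\text{for all }s<T .
\end{equation}

We now prove \eqref{surv}. Let $r=\varrho(s,y)$, $s_1=s+r^2$ and $T=s+2r^2$. At time $s_1$, the disc $\{\varrho<r\}$ contributes at most $\pi r^2$ to the integral in \eqref{lower}. By \eqref{cross}, the set $\{\varrho>Cr\}$ contributes at most $r^2$. So there is $y_1$ with $r\le\varrho(s_1,y_1)\le Cr$ and $u(s_1,y_1)\ge c$. Join $(s,y)$ to $(s_1,y_1)$ by a path $s'\mapsto\xi(s')+z(s')$, where $r\le|z|\le Cr$ and $|z'|\le C/r$. A bounded number of applications of Harnack's inequality along this path gives
\begin{equation}\label{hit}
\PP_{s,y}(\tau\le s+2r^2)\ge c_1>0 .
\end{equation}

Let $r_j=K^jr$, with $K\ge2$ large. Let $S_j$ be the first time at which $\varrho\ge r_j$ or the elapsed time equals $r_j^2$. If $\tau>S_j$, then $\varrho\le r_j$ at time $S_j$. By \eqref{hit}, with conditional probability at least $c_1$ we have $\tau\le S_j+2r_j^2$. By \eqref{cross}, the conditional probability that $\varrho$ reaches $r_{j+1}$ during that time is at most $c_1/2$, if $K$ is large. Also $3r_j^2<r_{j+1}^2$. Hence
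\[
\PP(\tau>S_{j+1}\mid\tau>S_j)\le1-c_1/2 .
\]
Since $S_j\le s+r_j^2$, this proves \eqref{surv}.

By \eqref{surv}, for each $s<T$ we have $u\to1$ uniformly on the support of $F_\eps(s,\cdot)$ as $\eps\to0$. Also $u(T,\cdot)=0$ off the curve. Integrating \eqref{bal} from $s$ to $T$ and letting $\eps\to0$ gives \eqref{flux}.
\end{proof}

\begin{lemma}\label{dens}
Let $r=\varrho(0,y_0)$. Under $\PP_{0,y_0}$, the time $\tau$ has a density $f$, and
\[
f(s)\le Cr^{2\theta}s^{-1-\theta}e^{-cr^2/s}.
\]
\end{lemma}

\begin{proof}
Let $I=(T_1,T_2]$ with $T_1>0$, and let $u_I(s,y)=\PP_{s,y}(\tau\in I)$. By \eqref{flux}, $\int u_I(s,y)\,dy\le2\pi|I|$ for all $s$. Local boundedness then gives
\begin{equation}\label{int}
u_I\le C|I|\,\varrho^{-2}.
\end{equation}

Next we bound $u_I$ up to the curve. For $0\le s<T_1$ let $\mathfrak m(s)=\sup_yu_I(s,y)$, and put $h=(T_1-s)/2$. If $\varrho(s,y)\le c_2\sqrt h$ with $c_2$ small, the Markov property and \eqref{surv} give $u_I(s,y)\le\frac14\mathfrak m(s+h)$. Otherwise \eqref{int} gives $u_I(s,y)\le C|I|/h$. So the finite number $Q=\sup_{0\le s<T_1}(T_1-s)\mathfrak m(s)$ satisfies $Q\le C|I|+Q/2$. Thus $Q\le C|I|$. Using the Markov property and \eqref{surv} once more,
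\[
u_I(0,y_0)\le\PP_{0,y_0}(\tau>T_1/2)\,\mathfrak m(T_1/2)\le C(r^2/T_1)^\theta\,|I|/T_1 .
\]

Finally, stop the process when $\varrho$ first equals $r/2$. By \eqref{cross} and \eqref{int},
\[
u_I(0,y_0)\le Ce^{-cr^2/T_2}\,|I|\,r^{-2}.
\]
Now let $I$ shrink to a point $s$. We use the first bound if $s\ge r^2$, and the second if $s<r^2$.
\end{proof}

The exit point of the full diffusion is $(x,\psi(t_0-\tau),t_0-\tau)$, where, given $\tau=s$, the variable $x$ has the Gaussian density $(4\pi s)^{-(n-2)/2}e^{-|x-x_0|^2/4s}$. By Lemma \ref{dens}, the parabolic measure is absolutely continuous with respect to $dx\,dt$. Its density at $(x,\psi(t_0-s),t_0-s)$ is at most
\[
Cr^{2\theta}s^{-n/2-\theta}\exp\Big(-c\,\frac{r^2+|x-x_0|^2}s\Big)\le\frac{Cr^{2\theta}}{(r+|x-x_0|+\sqrt s)^{n+2\theta}} .
\]
The set $\Sigma_\psi$, with the measure $dx\,dt$, is ADR of parabolic dimension $n$. The number $r$ is comparable to the parabolic distance from the pole to $\Sigma_\psi$. So the last bound is \eqref{major}, with $m=n$ and $\kappa=2\theta$. It also shows that continuous data are attained continuously, since $\tau<\infty$ almost surely by \eqref{surv}. Hence the $L^p$ Dirichlet problem is solvable for all $p\in(1,\infty)$.

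For the last assertion of Theorem \ref{graph}, take $\psi=(\psi_1,0)$, with $\psi_1$ the Lip$(1/2)$ function of Kaufman and Wu \cite{KW}. By \cite{LM}, $D_t^{1/2}\psi_1\notin\mathrm{BMO}$. \qed

\end{document}
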